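\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bv}{\mathsf{v}}
\newcommand{\bw}{\mathsf{w}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tq}{\tilde q}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
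\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum Groups and Curves of Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe how the equivariant Gromov--Witten classes of a Nakajima quiver variety $X$ depend on the K\"ahler variables, for every quiver and in every genus. Maulik and Okounkov wrote quantum multiplication by a divisor as a sum over the roots of a Lie algebra $\fg_Q$, each root contributing a simple pole. We prove that the classes of genus $g$ with $n$ arbitrary insertions have poles only at these roots. The order of each pole lies between $(2g-2+n)d$ and $(5g-5+2n)d$, where $d\le\frac12\dim X$ is the order of the pole of the quantum product. Consequently, each class is determined by an explicit finite set of curve degrees. The lower bound is the exact order for real roots when the framing is large. We also give a formula for all the classes, in terms of the trigonometric Casimir connection and the stationary phase expansion of an explicit Mellin--Barnes integral.
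\end{abstract}

\section{Introduction}

\subsection{Roots and poles}

\subsubsection{}
Let $Q$ be a quiver with vertex set $I$ and Cartan form $(\cdot,\cdot)_Q$. Loops and multiple edges are allowed. Let $X=\cM_{\theta,0}(\bv,\bw)$ be a nonempty Nakajima variety. We assume that all $\bv_i>0$ and that $\theta\cdot\eta\ne0$ for $0<\eta\le\bv$.

We work equivariantly for the maximal torus $\bT$ of $G_{\rm edge}\times G_\bw$. Its parameters $t=(\hbar,t_e,a_j)$ are the weights of the symplectic form, of the edges, and of the framing. The tautological bundles $\cV_i$ assign a degree $\beta\in\Z^I$ to each curve, and a divisor $\lambda=\sum\lambda_i\,c_1(\cV_i)$ to each $\lambda\in\C^I$.

The main theorem of Maulik and Okounkov \cite[Theorem 10.2.1]{MO} is the formula
\begin{equation}\label{MO}
\lambda*\ =\ \lambda\cup\ -\ \hbar\sum_{\theta\cdot\alpha>0}(\lambda\cdot\alpha)\,
\frac{\tq^\alpha}{1-\tq^\alpha}\,e_\alpha e_{-\alpha}+\text{scalar},
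\qquad \tq^\alpha=(-1)^{\varkappa\cdot\alpha}q^\alpha .
\end{equation}
Here $\alpha$ runs over the roots of their Lie algebra $\fg_Q$, $\varkappa$ is the theta characteristic, and the scalar is fixed by $\lambda*1=\lambda$.

By a \emph{root hypertorus} we mean an irreducible component of a divisor $\{\tq^\alpha=1\}\subset(\C^\times)^I$, where $\alpha$ is a root and $0<\alpha\le\bv$. Thus $\lambda*$ has at most simple poles on the root hypertori and no other poles.

\subsubsection{}
Formula \eqref{MO} counts rational curves with three insertions, one of which is a divisor. We remove these restrictions. For $n\ge1$ and $2g-2+n>0$, consider the Gromov--Witten classes
\[
\Omega_{g,n}(\gamma_1,\dots,\gamma_n)=\sum_\beta q^\beta\,
\mathrm{st}_*\Big([\Mb_{g,n}(X,\beta)]^{\rm vir}\cap\prod\ev_i^*\gamma_i\Big)
\in H^\bullet(\Mb_{g,n})\otimes\Q(t)[[q]],
\]
where $\mathrm{st}$ stabilizes the domain. The case $n=0$ is recovered by inserting $1$.

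\begin{Theorem}\label{t_main}
Let $Q$, $\bv$, $\bw$, $g$ and $n$ be arbitrary.
\begin{enumerate}
\item[\rm(i)] $\Omega_{g,n}$ is the expansion of a rational function on $(\C^\times)^I$ which is regular outside the root hypertori.
\item[\rm(ii)] Let $D$ be a root hypertorus and let $d$ be the order of the pole of the quantum product along $D$. Then $d\le\frac12\dim X$. The component of $\Omega_{g,n}$ in $H^{2m}(\Mb_{g,n})$ has a pole of order at most
\[
(2g-2+n+m)\,d
\]
along $D$, with equality for $m=0$.
\item[\rm(iii)] Suppose that $D$ belongs to a real root and that $\bw_i\ge4\bv_i$ for all $i$. Then the pole of $\Omega_{g,n}$ along $D$ has order exactly $(2g-2+n)\,d$.
\end{enumerate}
\end{Theorem}

The bound on $d$ is attained by cotangent bundles of projective spaces, see Section \ref{s_example}. Since $m\le3g-3+n$, the theorem leads to the following finiteness statement.

\begin{Corollary}\label{c_poly}
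Put $M=\frac12(5g-5+2n)\dim X$. Then
\[
\Omega_{g,n}\cdot\prod_{0<\alpha\le\bv}(1-\tq^\alpha)^M
\]
is a polynomial in $q$ with exponents in the zonotope $M\sum_\alpha[0,\alpha]$. Here $\alpha$ runs over roots, without multiplicity.
\end{Corollary}

\subsection{A formula in all genera}

\subsubsection{}
Let $x_k$ be the Chern roots of the tautological bundles. Write $i(k)$ and $i(j)$ for the vertices that carry $x_k$ and $a_j$. The half tangent bundle $T^{1/2}$ has the Chern roots
\[
x_l-x_k+t_e\ \ \big(e:i(k)\to i(l)\big),\qquad
x_k-a_j\ \ \big(i(k)=i(j)\big),\qquad
x_k-x_l\ \ \big(i(k)=i(l)\big),
\]
the last ones with multiplicity $-1$. We have $\varkappa=c_1(T^{1/2})\bmod2$. The Chern roots of $TX$ are these forms $y$ together with their partners $-\hbar-y$.

Unless stated otherwise, sums and products over $y$ run over the Chern roots of $TX$ with multiplicity, omitting the forms $x_k-x_k$. The Bethe equations are
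\begin{equation}\label{Bethe}
\prod_y y^{\,\partial_ky}=q_{i(k)},\qquad \partial_k=\partial/\partial x_k .
\end{equation}
A \emph{solution} will always mean one at which no $y$ vanishes, taken up to permutations of the $x_k$ at each vertex. It is \emph{nondegenerate} if
\[
\Delta(x)=\det\Big(\sum_y\frac{\partial_ky\,\partial_ly}{y}\Big)\prod_yy
\]
is nonzero.

\subsubsection{}
Let $\sG$ be the Stirling series
\[
\sG(y)=y^{-1/2}\exp\Big(-\frac{y\log y-y}{z}-\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac zy\Big)^{2m-1}\Big),
\qquad \sG(y-z)=y\,\sG(y).
\]
Put $\Phi=\prod_kq_{i(k)}^{x_k/z}\prod_y\sG(y)$, and let $\cW$ be the coefficient of $1/z$ in $\log\Phi$. For suitable branches of the logarithms, each solution $x$ is a critical point of $\cW$. If it is nondegenerate, the formal Gaussian integral
\[
\cI_x[f]=(2\pi z)^{-|\bv|/2}\int f\,\Phi\,dx
=e^{\cW(x)/z}\,\Delta(x)^{-1/2}\big(f(x)+O(z)\big)
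\]
is defined for every polynomial $f$. The coefficients of the last series are finite Feynman sums. They are rational in $x$ and $t$, with poles only where $\Delta$ or some $y$ vanishes.

The quantum connection is $\nabla_\lambda=z\partial_\lambda-\lambda*$, where $\partial_\lambda q^\beta=(\lambda\cdot\beta)q^\beta$. By \eqref{MO}, it is the trigonometric Casimir connection of $\fg_Q$. We call $\bw$ \emph{large} if $\bw_i\ge4\bv_i$ for all $i$.

\begin{Theorem}\label{t_formula}
Let $\bw$ be large. For generic $(q,t)$ the solutions $x$ are nondegenerate, and they index the idempotents $e_x$ of a basis of quantum cohomology, with $(e_x,e_x)=1/\Delta(x)$. For each $x$ there is a unique formal solution
\[
\bs_x=e^{\cW(x)/z}\,(\bs_{x,0}+z\,\bs_{x,1}+\cdots)
\]
of $\nabla\bs=0$ such that $(\bs_x,1)=\cI_x[1]$. The classes $\Omega_{g,n}$ are given by Givental's graph sum, recalled in Section \ref{s_GT}, with
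\[
R(z)\,e_x=\Delta(x)^{-1/2}e^{-\cW(x)/z}\,\bs_x .
\]
\end{Theorem}

For arbitrary $\bw$, the classes $\Omega_{g,n}$ are leading coefficients of those for a large framing, by Proposition \ref{p_limit}.

\subsection{Earlier work}

\subsubsection{}
The closest predecessor is the work of Pandharipande and Tseng \cite{PT} on the Hilbert scheme of points of $\C^2$. They determine its theory in all genera by the Givental--Teleman classification \cite{Giv,Tel} and prove that the series are rational. Genus one is studied further in \cite{IPT} for Hilbert schemes and in \cite{TY} for instanton moduli. Higher genus results for surfaces of type $D$ and for the local model of the standard flop are in \cite{BM,DS}.

In \cite{PT}, the matrix $R$ is fixed by Hodge integrals at isolated fixed points. The fixed loci of a general quiver variety have positive dimension. We show that for large framing a few isolated fixed points nevertheless control the whole spectrum.

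\subsubsection{}
Several ideas are borrowed. The equations \eqref{Bethe} are due to Nekrasov and Shatashvili \cite{NS}, and Mellin--Barnes solutions in genus zero were developed by Aganagic and Okounkov \cite{AO}. Computing $R$ by stationary phase is Givental's method for toric varieties \cite{Giv}. Enlarging the framing and then removing it is a device from the theory of quasimaps \cite{Ok,Sm}.

Hermitian forms are a familiar way to diagonalize Bethe subalgebras, see \cite{MG}. Our use of a projective cone to obtain such a form follows local Hodge theory \cite{Wi}. The last step of Theorem \ref{t_reg} resembles the analysis of coalescing eigenvalues in \cite{CDG}.

\subsection{Further directions}

Theorem \ref{t_main} determines the order of each pole within a factor of $5/2$. It falls short of the following natural statement.

\begin{Question}
Is the order always equal to $(2g-2+n)\,d$\,?
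\end{Question}

The proof shows that only the translation term of the graph sum could produce a higher pole. We rule this out only in case (iii).

\section{Preliminaries}

\subsection{Coefficients and flops}

\subsubsection{}\label{s_coef}
Degrees of cohomology classes are complex degrees. The module $H^\bullet_\bT(X)$ is free over $\Q[t]$, with a basis in degrees at most $\frac12\dim X$. As an algebra it is generated by the Chern classes of the $\cV_i$ \cite{MN}. Put $H=H^\bullet_\bT(X)\otimes\Q(t)$, with the Poincar\'e pairing $(\cdot,\cdot)$.

Let $\Lambda$ be the ring of series in $q$ with exponents in the cone dual to a small rational polyhedral neighborhood of $\theta$. This cone contains all effective classes, and those vectors $\pm\eta$ with $0<\eta\le\bv$ on which $\theta$ is positive.

Evaluation maps are proper and $c_1(X)\cdot\beta=0$. So the quantum product has coefficients in $\Lambda[t]$. Some nonzero polynomial in $t$ is a compactly supported class on $X$, and after multiplication by it $\Omega_{g,n}$ also has coefficients in $\Lambda[t]$. Hence $\Omega$ is a cohomological field theory over $K=\operatorname{Frac}\Lambda[t]$. Moreover, if it is rational in $q$, \emph{its poles in $q$ do not depend on $t$}.

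\subsubsection{}\label{s_flop}
Any two stability conditions are related by a flop $F$, the specialization of the graph of the isomorphism between the deformed varieties \cite[\S4.10]{MO}. Its transpose is its inverse, so $F$ is an isometry. It fixes $1$, and it preserves tautological classes in nonequivariant cohomology.

For a torus preserving the symplectic form we have $F\circ\Stab=\Stab\circ F'$. Here $F'$ is the flop of the fixed locus, up to signs that depend only on the polarizations.

\subsection{Shift operators}

\subsubsection{}
Let $\sigma_j$ be the cocharacter that scales the $j$th framing line, and put $i=i(j)$. Its fixed components are
\[
Z=\cM(\bv',\delta_i)\times\cM(\bv'',\bw-\delta_i),\qquad\bv'+\bv''=\bv .
\]
Normalize the two stable envelopes by $\Stab_\pm(\gamma)|_Z=e(N_\mp)\gamma$. Then $\Stab_\pm^{-1}$ is the adjoint of $\Stab_\mp$ \cite[Theorem 4.4.1]{MO}. Let $T_j$ be the substitution $a_j\mapsto a_j+z$, and put
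\begin{equation}\label{Dj}
\bD_j=\Stab_-\circ\,q^{-\bv'}T_j\circ\Stab_+^{-1}.
\end{equation}
These are the qKZ operators of \cite[Theorems 1.4.1 and 9.3.1]{MO}. They commute with each other and with $\nabla$. The value $s_j$ of $\bD_j$ at $z=0$ is an operator of quantum multiplication \cite[\S8.3]{MO}. By \eqref{Dj}, the matrices of $\bD_j^{\pm1}$ are Laurent polynomials in $q$, and flops intertwine them.

\subsubsection{}\label{s_shift}
In Section \ref{s_order} we need all cocharacters $\sigma$ of $\bT$. Let $T_\sigma$ be the substitution $t\mapsto t+z\sigma$. There are operators $\bD_\sigma=S_\sigma T_\sigma$ with the following properties, see \cite[Chapter 8]{MO} and \cite[\S3]{Ir}.
\begin{enumerate}
\item[(S1)] The matrix $S_\sigma$ is regular at $z=0$. For $\sigma$ in an open cone, its entries lie in a monomial multiple of $\Lambda[t,z]$.
\item[(S2)] $\bD_\sigma$ commutes with $\nabla$ and extends to an operator commuting with the big quantum connection.
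\item[(S3)] $\bD_{-\sigma}=\bD_\sigma^{-1}$, and $\big((\bD_\sigma\gamma)(z),(\bD_{-\sigma}\gamma')(-z)\big)=T_\sigma\big(\gamma(z),\gamma'(-z)\big)$.
\end{enumerate}
Property (S1) comes from the definition of $S_\sigma$ as a count of sections. The others follow from \cite[Theorem 3.14]{Ir}. That theorem conjugates $\bD_\sigma$ to $T_\sigma$ by the fundamental solution, normalized by the product of $\sG$ over the normal Chern roots of $X^\bT$.

\subsection{Reconstruction}\label{s_GT}

Suppose the quantum ring is semisimple. Over an algebraic closure, let $e_b$ be its idempotents, indexed by its characters $b$. Put
\[
\Delta_b=1/(e_b,e_b),\qquad \phi_b=\Delta_b^{1/2}e_b .
\]
The basis $\phi_b$ is orthonormal. By Teleman's theorem \cite{Tel}, in the form given in \cite{PPZ} and \cite[\S1]{PT}, there is a unique $R(z)\in1+z\End(H)[[z]]$ with $R(z)R^*(-z)=1$ for which $\Omega_{g,n}$ is the following sum over stable graphs, weighted by inverse orders of automorphism groups.
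\begin{itemize}
\item A leg carries $R(\psi)^{-1}\gamma_i$.
\item An edge carries $\sum_b\big(\phi_b\otimes\phi_b-R(\psi')^{-1}\phi_b\otimes R(\psi'')^{-1}\phi_b\big)/(\psi'+\psi'')$.
\item A vertex may have any number of unordered extra legs. Each carries the translation $\psi\,(1-R(\psi)^{-1})1$ and is then forgotten.
\item A vertex of genus $g'$ and total valence $n'$ carries $\sum_b\Delta_b^{(2g'-2+n')/2}\,(\phi_b,\cdot)^{\otimes n'}$.
\end{itemize}
By uniqueness, $R$ is defined over any field of definition of $\Omega$, and it is homogeneous of degree zero when $\deg z=1$.

For canonical coordinates $u_b$, the series $e^{u_b/z}R(z)\phi_b$ extend to formal solutions of the big quantum connection \cite[\S\S7--8]{Tel}. By the divisor equation they are annihilated by $\nabla$.

\section{The spectrum for large framing}

In Sections 3--5 the framing is large. We give $\hbar$ and the $t_e$ algebraically independent complex values and allow complex coefficients in $\Lambda$. By Section \ref{s_coef}, no information is lost.

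\subsection{Chern polynomials}

\subsubsection{}
Put
\[
C_i(u)=\prod_{i(k)=i}(u-x_k),\qquad P_i(u)=\prod_{i(j)=i}(u-a_j).
\]
For $i=i(j)$, define the classes $A_j=(-1)^{\bv_i}C_i(a_j)$ and $B_j=C_i(a_j-\hbar)$.

\begin{Lemma}\label{l_AB}
We have $s_jA_j=B_j$ and $(\bD_j\gamma,A_j)=T_j(\gamma,B_j)$ for all $\gamma$.
\end{Lemma}

\begin{proof}
By \eqref{Dj}, it suffices to show that $A_j$ and $B_j$ are the images under $\Stab_+$ and $\Stab_-$ of the unit of the component $\bv'=0$.

The class $A_j$ is supported where the map out of the $j$th framing line vanishes. All such points are attracted to the fixed locus. On the component $\bv'=0$, the class $A_j$ restricts to $e(N_-)$. On any other component its degree in $a_j$ is at most $\bv''_i$, while half the codimension is
\[
\bv''_i+\bv'\cdot(\bw-\delta_i)-(\bv',\bv'')_Q>\bv''_i .
\]
A class supported on the attracting locus vanishes if its degree on every component is less than half the codimension \cite[proof of Theorem 3.3.4]{MO}. Apply this to the difference of $A_j$ and the stable envelope. The argument for $B_j$ is symmetric.
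\end{proof}

\begin{Lemma}\label{l_rat0}
The quantum product is rational in $q$, and flops preserve it.
\end{Lemma}

\begin{proof}
Let $\widehat C(u)$ be the operator of quantum multiplication by $C_i(u)$. It solves the linear system
\[
(-1)^{\bv_i}s_j\,E(a_j)=E(a_j-\hbar),\qquad i(j)=i,
\]
for a matrix polynomial $E$. We claim that it is the only monic solution of degree $\bv_i$.

Indeed, suppose $E\ne0$ is a solution of degree $r<\bv_i$. Then $\widehat C(u-\hbar)E(u)-\widehat C(u)E(u-\hbar)$ vanishes at $\bw_i$ points, hence identically. But its coefficient of $u^{\bv_i+r-1}$ is $\hbar(r-\bv_i)$ times the leading coefficient of $E$.

Thus $\widehat C$ is rational in $q$ and is intertwined by flops. The coefficients of the $C_i$ generate the quantum ring, because they generate it at $q=0$.
\end{proof}

\subsection{Simple fixed points}

\subsubsection{}
Choose distinct framing lines $j(k)$ with $i(j(k))=i(k)$. The corresponding fixed component of the framing torus is the vector space $\prod_k\cM(\delta_{i(k)},\delta_{i(k)})$. Its origin $p$ is an isolated fixed point of $\bT$, with
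\[
x_k(p)=a_{j(k)}\ \text{ if }\theta_{i(k)}>0,\qquad
x_k(p)=a_{j(k)}-\hbar\ \text{ if }\theta_{i(k)}<0 .
\]
We call such points \emph{simple}. The weights of the $c_1(\cV_i)$ distinguish $p$ from every other fixed component. So $p$ deforms to an idempotent $e_p$ of rank one, which is a power series in $q$ over $\C(a)$.

\subsubsection{}
Suppose $\theta>0$. By Lemma \ref{l_rat0}, the product is regular on $U\times\C^{|\bw|}$ for a Zariski neighborhood $U$ of $q=0$ in $\C^I$. Let
\[
\Sigma\subset\C^{|\bv|}\times U\times\C^{|\bw|}
\]
be the set of $(x,q,a)$ such that the polynomials $C_i$ with roots $x$ form a joint eigenvalue. Each component of $\Sigma$ is finite and surjective over $U\times\C^{|\bw|}$.

For $q=0$, the $x_k$ are the weights of a stable representation fixed by $t$. Such a representation is generated by the framing. Call $t_e$ and $-\hbar-t_e$ the \emph{arrow weights}. We obtain:
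\begin{quote}
$(*)$ If $(x,0,a)\in\Sigma$, then every $x_k$ is reached from some $x_l$ with $P_{i(l)}(x_l)=0$ by a chain of Chern roots, each step following an arrow and subtracting its weight.
\end{quote}
The multiplicity of a weight that receives no such step is at most its multiplicity as a root of $P_i$.

\begin{Proposition}\label{p_simple}
Every irreducible component of $\Sigma$ contains the branch of a simple fixed point. In particular, the quantum ring is semisimple over $K$.
\end{Proposition}

\begin{proof}
Let $\Sigma'$ be a component.

\emph{Step 1: a closed form.} By $(*)$ for general $a$, the function $B_j$ is not identically zero on $\Sigma'$. By Lemma \ref{l_AB}, neither is $A_j$, and the eigenvalue of $s_j$ is $B_j/A_j$.

Take the coefficient of $z$ in $[\bD_j,\bD_l]=0$ and in $[\nabla_\lambda,\bD_j]=0$. Multiply by $(s_js_l)^{-1}$ and by $s_j^{-1}$, respectively, and take the trace against the projector onto the generalized eigenspace. The commutator terms drop out. We find that
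\[
\sum_kx_k\,d\log q_{i(k)}-\sum_j\log(B_j/A_j)\,da_j
\]
is closed on $\Sigma'$. Equivalently,
\begin{equation}\label{isotropic}
\sum_kdx_k\wedge d\log Y_k=0,\qquad
Y_k=q_{i(k)}\frac{P_{i(k)}(x_k+\hbar)}{P_{i(k)}(x_k)} .
\end{equation}

\emph{Step 2: the fibers are cosets.} Let $S$ be the closure of the image of $\Sigma'$ in $\C^{|\bv|}$, and let $r=\dim S$. Fix a very general $x\in S$ and a component $\Sigma'_x$ of the fiber over it. This is a closed subvariety of codimension $r$ in $U\times\C^{|\bw|}$.

A \emph{position} is a pair $c=(i(k),x_k)$ or $(i(k),x_k+\hbar)$. We write $P(c)$ for the value of $P_{i(k)}$ there. Since $\bw$ is large, these values are independent affine functions of the coefficients of the $P_i$.

By \eqref{isotropic}, the forms $\sum\xi_k\,d\log Y_k$ with $\xi\in T_xS$ vanish on $\Sigma'_x$. They are pulled back from invariant forms on the torus with coordinates $q_i$ and $P(c)$. The map from $\xi$ to this invariant form is defined over $\Q$. It is injective on the subspace where coinciding roots have equal $\xi_k$, because a finitely supported $\hbar$-periodic function is zero. This subspace contains $T_xS$.

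Hence the image of $\Sigma'_x$ in the torus has codimension at least $r$, and so exactly $r$. Its tangent spaces are translation invariant, so it is dense in a coset of a subtorus. By dimension, the image of $\Sigma'_x$ in the space of $(q,P)$ is the closure of the whole preimage of this coset. Moreover, $T_xS$ is defined over $\Q$. It is therefore independent of $x$, and $S$ is an affine subspace.

\emph{Step 3: moving to $q=0$.} Consider rational numbers $\nu_c\ge0$ such that
\begin{equation}\label{nu}
\sum_k\xi_k\,(\nu_{x_k}-\nu_{x_k+\hbar}-1)=0\qquad\text{for all }\xi\in T_xS .
\end{equation}
Scaling each $q_i$ by $\epsilon$ and each $P(c)$ by $\epsilon^{\nu_c}$ preserves the coset. Letting $\epsilon\to0$, we get a point $(x,0,a)\in\Sigma'$ at which $P(c)=0$ exactly when $\nu_c>0$. Apart from its values at the positions, the limit $P$ is arbitrary.

The system \eqref{nu} has a nonnegative solution, since one can arrange $\nu_{x_k}-\nu_{x_k+\hbar}=1$ for all $k$. So it has one with at most $r$ nonzero entries. By $(*)$, the $x_k$ then fall into at most $r$ groups, within which the differences are integer combinations of arrow weights. As $x$ is very general, these differences are constant on $S$. Hence there are exactly $r$ groups, and they move independently.

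Now \eqref{nu} splits into one equation for each group $G$, namely
\[
\sum_c(m_c-m_{c-\hbar})\,\nu_c=|G|,
\]
where $m_c$ is the multiplicity of the position $c$ in $G$. For any $c$ with $m_c>0=m_{c-\hbar}$, we may solve it with $\nu$ supported at $c$. Then all of $G$ is reached from $c$.

No nonempty sum of arrow weights vanishes, so there is only one such $c$. Thus $G$ lies at a single vertex, inside $c+\Z\hbar$. No arrow weight lies in $\Z\hbar$, so $G$ is concentrated at $c$. Choosing $P$ with a simple root at $c$ gives $|G|=1$.

Therefore $r=|\bv|$, and the coset is $\{Y_k=\text{const}\}$. Taking $\nu_{x_k}=1$ and $\nu_{x_k+\hbar}=0$, we reach every general $P$ with $C_i\mid P_i$. So $\Sigma'$ contains the generic point of the locus of some simple fixed point at $q=0$. The multiplicity there is one.
\end{proof}

By Lemma \ref{l_rat0}, semisimplicity holds for every $\theta$.

\section{Stationary phase}

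In this section $\theta$ is arbitrary and $p$ is a simple fixed point. Put
\[
\Gamma_p=\prod_kq_{i(k)}^{x_k(p)/z}\prod_{y\in T_pX}\sG(y).
\]

\subsection{The formal solution at a simple point}

\begin{Lemma}\label{l_sp}
For a suitable additive constant in $u_p$, the section $\bs_p=e^{u_p/z}R(z)\phi_p$ has the form $\Gamma_p\,([p]+O(q))$, with coefficients in $H((z))$. It satisfies $\bD_j\bs_p=\bs_p$ for all $j$.
\end{Lemma}

\begin{proof}
For large $g$, the classes $\psi_1,\psi_2,\kappa_1,\kappa_2,\dots$ on the open part $M_{g,2}$ are algebraically independent in any given range of degrees \cite{Lo}. There, modulo $\psi_1$ and the $\kappa_m$, the graph sum gives
\[
\Omega_{g,2}(e_p,\gamma)=\Delta_p^{\,g}\,(R(-\psi_2)e_p,\gamma).
\]
The left side is a power series in $q$. Its constant term is $\gamma|_p\,e(\mathbb E^\vee\otimes T_pX)/e(T_pX)$, where $\mathbb E$ is the Hodge bundle. By Mumford's formula, $R(z)e_p$ is thus a power series with constant term
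\[
\frac{[p]}{e(T_pX)}\exp\Big(-\sum_{y\in T_pX}\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac zy\Big)^{2m-1}\Big).
\]
This proves the first claim.

Next, let $\Gamma_p\sum q^\beta h_\beta$ be a flat section with $\theta\cdot\beta$ bounded below. A lowest coefficient satisfies $\lambda\cup h_\beta=(\lambda|_p+z\,\lambda\cdot\beta)\,h_\beta$ for all $\lambda$. So $\beta=0$ and $h_0$ is a multiple of $[p]$. It follows that $\bD_j\bs_p=c\,\bs_p$ with $c$ independent of $q$.

Apply $\Stab_-^{-1}$ to this equation and take the leading term on the component of $X^{\sigma_j}$ containing $p$. We get
\[
q^{-\bv'}\,T_j\big(\Gamma_p\,e(N_+)|_p\big)=c\;\Gamma_p\,e(N_-)|_p .
\]
The relation $\sG(y-z)=y\,\sG(y)$ gives $c=1$.
\end{proof}

\subsection{Comparison with the integral}

\subsubsection{}
Exactly $|\bv|$ of the forms $y$ vanish at $p$, namely $y_k=\varepsilon_k(x_k-x_k(p))$ with $\varepsilon_k=\operatorname{sgn}\theta_{i(k)}$. Equations \eqref{Bethe} have a unique power series solution $x$ in which each $y_k$ is $q_{i(k)}^{\varepsilon_k}$ times a unit. It is nondegenerate.

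We use two standard properties of formal Gaussian integrals. They commute with differentiation in parameters, and they are unchanged when a variable is translated by $z$.

\begin{Lemma}\label{l_MB}
For this solution, $\cI_x[f]=\Gamma_p\,(f(p)+O(q))$, with coefficients in $\C(a)((z))$.
\end{Lemma}

\begin{proof}
Expanding the other factors at $p$, we write
\[
\Phi=\Gamma_p\,e^{\chi(y,z)/z}\prod_k\hat q_k^{\,y_k/z}\,\sG(y_k).
\]
Here $\hat q_k$ is a nonzero multiple of $q_{i(k)}^{\varepsilon_k}$. The power series $\chi$ has no terms of degree less than two, and $\chi(0,z)=0$. Treat the $\hat q_k$ as independent variables.

Translation by $z$ shows that the formal integral of $\hat q^{\,y/z}\sG(y)$ is killed by $z\hat q\,\partial_{\hat q}-\hat q$. By homogeneity, it equals $e^{\hat q/z}$. Inserting $y$ amounts to applying $z\hat q\,\partial_{\hat q}$.

Now give $y_k$, $\hat q_k$ and $z$ weight one. Then $e^{\chi/z}$ is $1$ plus terms of positive weight, each polynomial in $y$. Integrating weight by weight, we obtain
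\[
\cI_x[f]=\Gamma_p\sum_{m_k\ge0}\ \prod_k\frac{\hat q_k^{\,m_k}}{m_k!\,z^{m_k}}\ \big(f\,e^{\chi/z}\big)\Big|_{y=zm}.
\]
This has the required form.
\end{proof}

\begin{Proposition}\label{p_MB}
We have $(\bs_p,f)=\cI_x[f]$ for all $f$ in the linear span of the coefficients of the $C_i$.
\end{Proposition}

\begin{proof}
Both sides define functionals $L$ such that
\[
z\partial_\lambda L[1]=L[\lambda],\qquad T_jL[B_j]=L[A_j].
\]
For the left side, use flatness and Lemmas \ref{l_AB} and \ref{l_sp}. For the right side, use $T_j(B_j\Phi)=A_j\Phi$.

Write their difference as $\Gamma_p\sum q^\beta L_\beta$. We know that $L_0=0$, and we argue by induction on $\theta\cdot\beta$. The second relation for $j=j(k)$ expresses $L_\beta[C_{i(k)}(x_k(p))]$ through $L_{\beta-\varepsilon_k\delta_{i(k)}}$, so it vanishes. These $|\bv|$ elements span the hyperplane of those $f$ that vanish at $p$. Hence $L_\beta[f]=f(p)\,L_\beta[1]$. The first relation now reads $z(\lambda\cdot\beta)L_\beta[1]=0$.
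\end{proof}

\subsubsection{Proof of Theorem \ref{t_formula}}\label{s_irr}
Fix $q$. For given $x$, equations \eqref{Bethe} have the form $P(x_k)=c_kP(x_k+\hbar)$. At each vertex the points $x_k$ and $x_k+\hbar$ are pairwise distinct, so these are independent linear conditions on $P$. Hence the pairs $(x,P)$ form a smooth irreducible variety of dimension $|\bw|$. Two facts follow, \emph{for every} $q\in(\C^\times)^I$.
\begin{itemize}
\item For general $a$, all solutions are nondegenerate.
\item All solutions are conjugate over the field of functions of $P$.
\end{itemize}

By Proposition \ref{p_MB}, the branch of $p$ is a solution $x$, and it satisfies $\Delta_p=\Delta(x)$ and $(\bs_p,1)=\cI_x[1]$. For $\theta>0$, Proposition \ref{p_simple} then shows that every branch is a solution. The spectrum is invariant under permutations of the framing lines at each vertex, so every solution occurs. By Lemma \ref{l_rat0}, the same holds for every $\theta$.

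Thus all branches are conjugate to that of $p$ over the subfield of $K$ fixed by these permutations. The matrix $R$ is invariant under this Galois group, by uniqueness. Hence all branches satisfy
\begin{equation}\label{all}
\Delta_x=\Delta(x),\qquad(\bs_x,1)=\cI_x[1],\qquad\bD_j\bs_x=\bs_x .
\end{equation}
The joint eigenvalue of the divisors is simple on the branch of $p$, and so on every branch. This gives the uniqueness of $\bs_x$. \qed

\section{Location of the poles}

\subsection{Degeneration of solutions}

Let $D\subset(\C^\times)^I$ be any prime divisor. Approach a very general point $q_0\in D$ transversally, with $a$ fixed and very general.

\begin{Lemma}\label{l_deg}
Suppose that the eigenvalues of all $\lambda*$ stay bounded on a branch $x$. Then $x$ tends to a nondegenerate solution at $q_0$. Distinct branches of this kind have distinct limits.
\end{Lemma}

\begin{proof}
\emph{No root escapes.} Otherwise, let $\rho$ be a root of fastest growth. Group the roots according to the limit $\xi$ of $x_k/\rho$, and let $\eta_\xi$ be the dimension vector of each group. Rewrite \eqref{Bethe} as
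\[
\tq_{i(k)}=\prod_{y\in T^{1/2}}\Big(\frac y{y+\hbar}\Big)^{\partial_ky},
\]
and multiply over a group with $\xi\ne0$. The factors internal to the group cancel. With $\bar y=\lim y/\rho$, we get
\[
\tq^{\,\eta_\xi}=1-\frac\hbar\rho\sum_{y\in T^{1/2},\ \bar y\ne0}\frac{\partial_\xi y}{\bar y}+o(1/\rho),
\]
where $\partial_\xi$ is the sum of the $\partial_k$ over the group.

Thus $\tq^{\,\eta_\xi}=1$ on $D$. Hence $\eta_\xi=k_\xi\eta$ for a single vector $\eta$, and $\log\tq^{\,\eta_\xi}=k_\xi\epsilon$ with $\rho\epsilon$ bounded. Multiply by $\rho\xi$ and sum over $\xi\ne0$. Euler's identity gives
\[
\rho\epsilon\sum_\xi k_\xi\,\xi=-\hbar\cdot\#\{y\in T^{1/2}:\bar y\ne0\}+o(1).
\]
Counted with multiplicity, this number of forms is at least $\sum_\xi\eta_\xi\cdot(\bw-2\bv)>0$. So $\sum k_\xi\xi\ne0$. Then the eigenvalue $\sum_kx_k$ is unbounded, a contradiction.

\emph{No $y$ vanishes in the limit.} At each vertex, at most $2\bv_i$ framing weights equal one of the limits of $x_k$ or $x_k+\hbar$. Call these weights $a^0$, and let $P^1$ be the factor of $P$ formed by the others. Consider the map
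\[
\mu:(C,a^0,P^1,q)\longmapsto\Big(C,\ a^0,\ q_i\frac{P^1_i(u+\hbar)}{P^1_i(u)}\bmod C_i(u)\Big),
\]
defined where $P^1$ does not vanish at any $x_k$ or $x_k+\hbar$. It is a submersion even for fixed $q$. Indeed, $\deg P^1_i\ge2\bv_i$, so $d\log P^1_i$ is arbitrary modulo $C_i(u)C_i(u-\hbar)$, and the operator $f(u)\mapsto f(u+\hbar)-f(u)$ is surjective on polynomials.

The Bethe equations prescribe the last coordinate as a function of $(C,a^0)$. So the solutions form $\mu^{-1}(L)$, where $L$ is a graph over an open set. The boundary $\overline L\setminus L$ has codimension greater than $|\bv|$. Its preimage in the fiber $q=q_0$ therefore has dimension less than $|\bw|$, and it misses general $a$.

Finally, the limit is nondegenerate by Section \ref{s_irr}, so only one branch tends to it.
\end{proof}

\subsection{Regularity of the graph sum}

\begin{Proposition}\label{p_large}
For large $\bw$, Theorem \ref{t_main}{\rm(i)} holds, and flops preserve the rational functions $\Omega_{g,n}$.
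\end{Proposition}

\begin{proof}
For a monomial $T^m$ in the $T_j$, equations \eqref{all} give
\begin{equation}\label{linear}
\ell_m(\bs_x)=T^m\,\cI_x[1].
\end{equation}
Here $\ell_m$ is a linear functional built from the $\bD_j$. It is a Laurent polynomial in $q$, and it equals $(s^{-m}\,\cdot\,,1)$ at $z=0$.

The values of $C_i(u-\hbar)/C_i(u)$ at $\bw_i$ points determine $C_i$. So the $s_j$ separate distinct solutions. We can thus choose $\dim H$ exponents $m$ for which the matrix $V=(s^{-m}(x))_{m,x}$ is invertible. Then \eqref{linear} determines $R(z)e_x$ rationally in $x,q,t$, in a way that is preserved by flops. The graph sum is symmetric in the solutions. Hence it is rational and flop invariant.

Now suppose $D$ is not a root hypertorus. By \eqref{MO}, Lemma \ref{l_deg} applies to all branches. Hence, at the generic point of $D$, each $\Delta(x)$ is a unit, the Feynman sums are regular, and we may take $\det V$ to be a unit.

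The Gram matrix of the regular functionals $\ell_m|_{z=0}$ is $V\operatorname{diag}(\Delta(x)^{-1})V^{\mathsf t}$. So they form a basis along $D$. By \eqref{linear}, all $R(z)e_x$ are regular along $D$, and therefore so is the graph sum. Since poles do not depend on $t$, the proposition follows.
\end{proof}

\section{Arbitrary framing}

\subsection{A leading coefficient}

\subsubsection{}
Let $Y=\cM(\bv,\bw)$ be arbitrary and put $X=\cM(\bv,\bw+\bw')$. Let $\C^\times$ scale the new framing, that is, add a parameter $u$ to each new $a_j$. The fixed components are
\[
Z_\eta=\cM(\bv-\eta,\bw)\times\cM(\eta,\bw').
\]
They have codimension $2c_\eta$, where
\[
c_\eta=(\bv-\eta)\cdot\bw'+\eta\cdot\bw-(\bv-\eta,\eta)_Q .
\]
Note that $Z_0=Y$. Take $\bw'$ so big that $\bw+\bw'$ is large and $c=c_0$ exceeds every other $c_\eta$.

Polarize $Z_\eta$ by $u^{c_\eta}$, and identify the variables $\tq$ of $X$ and $Y$. For a class $\gamma$ on the fixed locus which does not involve $u$, let $\gamma^0$ be its component on $Y$.

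\begin{Proposition}\label{p_limit}
As $u\to\infty$, we have
\[
\Omega^X_{g,n}(\Stab\gamma_1,\dots,\Stab\gamma_n)=(-1)^{(g-1)c}\,u^{(2g-2+n)c}\,
\Big(\Omega^Y_{g,n}(\gamma_1^0,\dots,\gamma_n^0)+O(1/u)\Big).
\]
\end{Proposition}

\begin{proof}
We use virtual $\C^\times$-localization \cite{GP}. A node of a fixed stable map is \emph{broken} if its smoothing has nonzero weight. Localization contributions factor at broken nodes. A \emph{tail} is a maximal unmarked connected subcurve of genus zero that is attached at a single broken node. Removing the tails leaves the \emph{core}.

\emph{Tails.} Together with its smoothing factor, a tail contributes an insertion of degree one at a point of the core. The moduli of tails are proper over the fixed locus, so this insertion is a series in $1/u$ with nonlocalized coefficients. It is divisible by $\hbar$, because the symplectic form gives a trivial quotient of the obstruction space \cite[\S7.2]{MO}. Hence it equals $\text{const}\cdot\hbar+O(1/u)$.

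\emph{The core.} Let $C_\nu$ be the connected components of the fixed locus in the core, including isolated points. Suppose $C_\nu$ has genus $g_\nu$, carries $n_\nu$ of the original markings, meets $e_\nu$ moving branches, and maps to a component of codimension $2c_\nu$.

Consider a moving $\mathbb P^1$ from $Z$ to $Z'$. Since $TX\cong T^*X$ equivariantly, Serre duality shows that the invariant part of $\chi(f^*TX)$ has rank $\frac12(\dim Z+\dim Z')$. So the virtual normal bundle of the core has rank
\[
\sum_\nu c_\nu\,(2-2g_\nu-e_\nu)+B,
\]
where $B$ is the number of broken nodes of the core. Each marking on $C_\nu$ contributes $u$-degree at most $c_\nu$. The total degree is therefore at most
\[
\sum_\nu c_\nu\chi_\nu-B,\qquad\chi_\nu=2g_\nu-2+e_\nu+n_\nu .
\]
We have $\sum\chi_\nu=2g-2+n$.

We claim that all $\chi_\nu\ge0$. Otherwise $(g_\nu,e_\nu,n_\nu)=(0,1,0)$ for some $\nu$. Follow the moving components from $C_\nu$. If we meet a broken node, we have found a bigger tail. If not, the core is a rational chain with at most one marking. Both are impossible.

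Thus the degree is at most $(2g-2+n)c$, and equality requires $B=0$. If $B=0$ and some component moves, then all do, which contradicts $2g-2+n>0$. So in the leading terms the core maps to the fixed locus, and hence to $Y$. To leading order, any tails then insert the unit class at forgotten markings, so they contribute zero. What remains is $\Omega^Y_{g,n}$, twisted in degree $\beta$ by
\[
(-1)^{(g-1)c+c_1(N_-)\cdot\beta}\,u^{(2g-2)c}.
\]
Finally, $c_1(N_-)\equiv\varkappa_X+\varkappa_Y$ modulo $2$.
\end{proof}

\subsubsection{Proof of Theorem \ref{t_main}(i)}\label{s_flopall}
Combine Propositions \ref{p_large} and \ref{p_limit}. \qed

\medskip
By Section \ref{s_flop}, the same argument shows that one of the maps $\pm F$ preserves the classes $\Omega^Y_{g,n}$. This map is then a ring homomorphism, so the sign is plus. Thus flops preserve $\Omega_{g,n}$ for every $\bw$.

\subsection{Growth of eigenvalues}

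Let $D$ be a root hypertorus, with local equation $\delta$.

\begin{Lemma}\label{l_growth}
If $\gamma\in H^\bullet_\bT(Y)$ has degree $k$, then the eigenvalues of $\gamma*$ are $O(\delta^{-k})$.
\end{Lemma}

\begin{proof}
Let $\mathcal O_D$ be the local ring of $D$, and let $\cG=\mathcal O_D[t,\hbar/\delta]$, graded with $\deg\delta=0$. We claim that the structure constants of $Y$ lie in $\cG$. Granting this, $\delta^k\gamma*$ preserves the lattice spanned by the $\delta^{\deg\gamma_a}\gamma_a$, where $\gamma_a$ is a homogeneous basis. The lemma follows.

Let $N=H^\bullet_\bT(X)\otimes\cG((1/u))$ and $\lambda=\sum c_1(\cV_i)$. By \eqref{MO} and \cite[\S10.1]{MO}, the matrix of $\lambda*$ in the stable basis is $u\,|\eta|$ plus a matrix over $\cG$. So its spectral projector $\Pi$ for the block $\eta=0$ has entries in $\cG[[1/u]]$. It is multiplication by a quantum idempotent. Modulo $\hbar/\delta$, it is the classical projector onto $Y$.

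Choose homogeneous tautological classes $f_a$ on $X$ that restrict to the $\gamma_a$. The $\Pi f_a$ are a basis of $\Pi N$ modulo $\hbar/\delta$. By homogeneity, the other terms of their determinant have lower degree in $u$. So they are a basis of $\Pi N$.

Compact curves in $X$ lie in the locus where some map between $V_i$ and the framing space has rank less than $\bv_i$, since other representations are simple. The codimension of this locus tends to infinity with $\bw'$. Thus we may assume that $f_a*f_{a'}=f_a\cup f_{a'}$. Then
\[
\Pi f_a*\Pi f_{a'}=\Pi(f_a\cup f_{a'})\in\Pi N,
\]
so $\Pi N$ is closed under $*$. By Proposition \ref{p_limit}, the leading coefficient of $\Pi\Stab\gamma_a*\Pi\Stab\gamma_{a'}$ is the product of $\gamma_a$ and $\gamma_{a'}$ on $Y$. This proves the claim.
\end{proof}

\section{Order of the poles}\label{s_order}

From now on $X$ is arbitrary, and all the parameters $t$ are variables.

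\subsection{Positivity}

\subsubsection{}
Replace each arrow by the transpose of the opposite arrow. This defines an isomorphism $\tau:\cM_{\theta,0}\to\cM_{-\theta,0}$ that dualizes the $\cV_i$. It is equivariant for the involution
\[
t\mapsto t^\vee=(\hbar,\ -\hbar-t_e,\ \hbar-a_j).
\]
Put $\Theta=\tau^*F$. Since $\tau$ conjugates $F$ to its inverse, $\Theta$ is an involutive isometry. By Section \ref{s_flopall}, it takes the product at $(q,t)$ to the product at $(q^{-1},t^\vee)$.

Call $t$ \emph{unitary} if $\bar t=t^\vee$ and $\hbar<0$. Such parameters are Zariski dense. For them, $\Theta$ followed by complex conjugation is an antilinear involution $J$ of the specialized cohomology $H_t$.

\begin{Lemma}\label{l_pos}
The Hermitian form $(\gamma,J\gamma')$ on $H_t$ is positive definite.
\end{Lemma}

\begin{proof}
The real part of $t$ gives all arrows the weight $h=-\hbar/2>0$. So $X^t$ is compact and the form is nondegenerate. The unitary locus is connected, so we may assume that $t$ is real and $h=1$.

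Let $\overline X=(X\times\C)/\!/\C^\times$ be the compactification defined by this contracting action. It is a projective orbifold. The class $h$ is the pull-back of an ample class under a semismall map from $\overline X$. Hence $h$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. This is proved in \cite{dCM} for a smooth source. For an orbifold it follows from Saito's direct image theorem \cite[Th\'eor\`eme 5.3.1]{Sa}, because the direct image of the shifted constant sheaf is perverse.

The unstable locus in $X\times\C$ has codimension greater than $\frac12\dim X$. So for $k\le\frac12\dim X$ we have $H^{2k}_{\C^\times}(X)=H^{2k}(\overline X)$. On this space the pairing at $h=1$ is
\[
\int_{\overline X}\gamma\,\gamma'\,h^{\dim X-2k}.
\]
All classes are algebraic. Thus $H_t$ is the orthogonal sum of the primitive parts $P_k$, and the real pairing is $(-1)^k$-definite on $P_k$.

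The map $\Theta$ preserves the pairing and the filtration by degree, so it preserves each $P_k$. Its action on $P_k\cong H^{2k}(X)$ dualizes tautological classes, and is therefore $(-1)^k$.
\end{proof}

\subsubsection{}\label{s_frame}
If all $|q_i|=1$, then $J$ is an antilinear automorphism of the quantum ring. Hence the multiplication operators are closed under adjoints. So the ring is semisimple, $Je_b=e_b$, and the $\phi_b$ have Hermitian norm one. In particular, Section \ref{s_GT} applies to $X$, and $R$ is rational in $(q,t)$.

Let $D$ be a root hypertorus. Its intersection with the compact torus is Zariski dense in it. Choose a very general point $q_0$ of this intersection and restrict to a transversal curve $q=q_0e^{\delta\lambda}$, with $\lambda\in\Z^I$. Orders along $D$ may be computed on this curve.

Let $\bk$ be an algebraic closure of $\C(t)$. The $\phi_b$ are Puiseux series in $\delta$ over $\bk$. They are bounded for imaginary $\delta$ and unitary $t$. So they have limits at $\delta=0$, and these limits form an orthonormal basis. The local monodromy fixes the limits, and hence fixes each $\phi_b$. We conclude that
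\begin{equation}\label{frame}
\text{the $\phi_b$ form a basis of } H\otimes\bk[[\delta]].
\end{equation}

\subsection{Absence of turning points}

Eigenvalues of $\lambda*$ may collide along $D$. In general, such a collision creates poles in the formal solutions. Here the shift operators prevent this.

\begin{Theorem}\label{t_reg}
Every coefficient of $R(z)$ is regular along $D$.
\end{Theorem}

\begin{proof}
Put $f_b=R(z)\phi_b$ and $N=H\otimes\bk[[\delta,z]]$. We must show that $f_b\in N$. We have $\nabla f_b=-u_b'f_b$, where $\nabla=z\partial_\delta-\lambda*$ and primes denote $\partial_\delta$.

Choose a basis of $\operatorname{Lie}\bT$ consisting of cocharacters $\sigma$ in the cone of (S1). Formal solutions of the big connection are unique up to scalars. So (S2) gives $\bD_\sigma f_b=g_{\sigma,b}f_b$, and (S3) gives
\begin{equation}\label{even}
g_{\sigma,b}(z;t)=g_{\sigma,b}(-z;t+z\sigma).
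\end{equation}

\emph{Step 1: continuation to $D$.} The matrix $S_\sigma$ is a polynomial in $(t,z)$. For fixed generic $(t,z)$, it is a formal solution of a linear system in $q$ with regular singularities. So it converges and continues analytically. Near $D$ it is a finite sum of terms $\delta^e(\log\delta)^k\cdot(\text{holomorphic})$. By interpolation at finitely many values of $(t,z)$, the same is true of each coefficient of the polynomial. The identities above persist under continuation.

\emph{Step 2: splitting.} Consider an operator on $N$ that is linear modulo $z$, such as $\delta\nabla$. The decomposition of its reduction modulo $(\delta,z)$ into generalized eigenspaces lifts uniquely to an invariant decomposition. Indeed, at each order one inverts the commutator with the reduction on the off-diagonal blocks. Uniqueness holds over $\bk((\delta))$ as well. So each summand for $\delta\nabla$ is spanned over $\bk((\delta))[[z]]$ by some of the $f_b$, and this span is preserved by the $\bD_\sigma$.

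The residue of $\lambda*$ is semisimple by \eqref{frame}. By \eqref{MO} it is $\hbar$ times an operator of degree zero, so its eigenvalues are constant multiples of $\hbar$. On each summand, subtract this scalar pole from $\nabla$ and from the $u_b'$. Then $\nabla$ preserves the summand.

After multiplication by a constant power of $\delta$, each $\bD_\sigma$ commutes with the new $\nabla$. Its matrix then solves a differential equation with no pole, so by Step 1 it is a power series in $\delta$. Modulo $z$ it is diagonal, with nonzero entries whose logarithmic derivatives in $\delta$ are regular. Hence it is invertible.

Now split further according to the eigenvalues of the $\bD_\sigma$ modulo $(\delta,z)$. Let $N'$ be one of the resulting summands. We may assume that $u_b(0)=0$ for the branches $b$ that occur in it.

\emph{Step 3: a connection in $z$.} Divide $\bD_\sigma$ by its eigenvalue on $N'/(\delta,z)N'$. Its logarithm then converges on $N'$ and satisfies the Leibniz rule for $z\partial_\sigma$.

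Let $E=z\partial_z+\sum t_\sigma\partial_\sigma+\deg$ be the grading operator, where the $t_\sigma$ are the coordinates dual to our basis. It acts on every $f_b$ by $\frac12\dim X$, and it preserves $N'$. The operator
\[
\cD=zE-\sum_\sigma t_\sigma\log\bD_\sigma
\]
on $N'$ is $\bk[[\delta]]$-linear. It satisfies the Leibniz rule for $z^2\partial_z$ and commutes with $z^{-1}\nabla$.

It is also diagonal in the frame $f_b$. By \eqref{even}, the term linear in $z$ of its eigenvalue is independent of $b$ and $\delta$. Subtract this term. The commutation with $z^{-1}\nabla$ then gives
\[
\cD f_b=(u_b+O(z^2))f_b .
\]

\emph{Step 4: a normal form.} By \eqref{frame}, $N'$ has a basis congruent to the $\phi_b$ modulo $z$. Put $\mathsf U=\operatorname{diag}(u_b)$. In this basis
\[
\nabla=z\partial_\delta-\mathsf U'-z[\mathsf U',\Xi]+O(z^2),\qquad
\cD=z^2\partial_z+\mathsf U+z[\mathsf U,\Xi]+O(z^2),
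\]
for some matrix $\Xi$ over $\bk((\delta))$. The matrix $[\mathsf U',\Xi]$ is regular and $\mathsf U(0)=0$. So $[\mathsf U,\Xi]$ vanishes at $\delta=0$. Therefore $z^{-2}\cD$ has no pole on $N'/\delta N'$, and we can choose a flat basis there.

By solving an ordinary differential equation in $\delta$, extend it to a basis of $N'$ in which $\nabla=z\partial_\delta-\mathsf A(\delta)$, with $\mathsf A$ independent of $z$. Write $\cD=z^2\partial_z+\mathsf C$. Then
\[
\mathsf C'=\mathsf A+z^{-1}[\mathsf A,\mathsf C],\qquad\mathsf C|_{\delta=0}=0 .
\]
The Taylor coefficients of the solution are polynomials in $1/z$. They are also regular at $z=0$. So $\mathsf C$ is independent of $z$, $\mathsf A=\mathsf C'$, and $[\mathsf C',\mathsf C]=0$.

The matrix $\mathsf C$ is conjugate to $\mathsf U$. A semisimple matrix that commutes with its derivative has constant eigenspaces. The equation $z\partial_\delta f_b=(\mathsf A-u_b')f_b$ now shows that $f_b$ lies in the eigenspace for $u_b$ and that its coordinates do not depend on $\delta$. Thus $f_b\in N'$.
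\end{proof}

\subsection{Proof of Theorem \ref{t_main}}

\subsubsection{Part (ii)}
Let $d_b\ge0$ be the order of vanishing of $\Delta_b^{-1/2}=(1,\phi_b)$ at $\delta=0$. The part of $\Omega_{g,n}$ of degree zero is
\[
\sum_b\Delta_b^{(2g-2+n)/2}\,(\phi_b,\cdot)^{\otimes n}.
\]
By \eqref{frame}, it has a pole of order exactly $(2g-2+n)\max d_b$. The case $(g,n)=(0,3)$ shows that $\max d_b=d$. Since $\Delta_b^{1/2}$ is an eigenvalue of $\phi_b*$, Lemma \ref{l_growth} gives $d\le\frac12\dim X$.

By Theorem \ref{t_reg}, all legs and edges of the graph sum are regular in the basis $\phi_b$. So a graph with $k$ extra legs has a pole of order at most $(2g-2+n+k)d$. The translation is divisible by $\psi^2$, so this graph contributes only in degrees $m\ge k$. \qed

\subsubsection{Part (iii)}
An extra leg at a vertex of color $b$ contributes the factor $\psi\,\big(1-\Delta_b^{1/2}(1,f_b(-\psi))\big)$. So it suffices to prove that
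\begin{equation}\label{unit}
(1,f_b(z))=O(\delta^{d_b})\quad\text{to all orders in }z .
\end{equation}

Let $\alpha>0$ be the real root. The root spaces for $\pm\alpha$ are lines, and no other multiple of $\alpha$ is a root \cite{BD,SV}. So they generate a copy of $\mathfrak{sl}_2$. Since $\bw$ is large, the eigenspaces of the residue of $\lambda*$ are
\[
H_k=e_\alpha^k\,\big(\ker e_{-\alpha}\text{ on }\cM(\bv-k\alpha,\bw)\big).
\]
On $\cM(\bv-k\alpha,\bw)$, the kernel of $e_{-\alpha}$ contains $1$ for degree reasons. So it is the kernel of the residue.

By Lemma \ref{l_deg}, this kernel has a basis of eigenvectors that correspond to distinct solutions at $q_0$. These are separated by the $s_j$, and they are all conjugate by Section \ref{s_irr}. On $D$, the operator $e_\alpha$ commutes with the $s_j$ up to sign. This follows from \eqref{Dj}, since $e_\alpha$ is primitive and $\tq^\alpha=1$. Hence the branches with $\phi_b(0)\in H_k$ are all conjugate. In particular, they have a common value $d_b=d^{(k)}$.

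If $\deg\gamma<d^{(k)}$, then $(\gamma,\phi_b)=\Delta_b^{-1/2}b(\gamma)$ vanishes at $\delta=0$ for these branches, by Lemma \ref{l_growth}. So $H_k$ contains no nonzero combination of classes of degree less than $d^{(k)}$.

Let $\Pi=\sum\delta^l\,\Pi_l$ be the flat projector that lifts $H_k$, as in Step 2 above. The residue preserves the filtration by degree, and the other coefficients of $\lambda*$ raise it by at most one. By the recursion for $\Pi$, the operator $\Pi_l$ raises it by at most $l$. The first nonzero coefficient of $\Pi1$ lies in $H_k$. Therefore $\Pi1=O(\delta^{d^{(k)}})$. Since
\[
\Pi1=\sum_{\phi_b(0)\in H_k}(1,f_b(-z))\,f_b(z),
\]
this proves \eqref{unit}. \qed

\subsubsection{Proof of Corollary \ref{c_poly}}
By parts (i) and (ii), the product is a Laurent polynomial. Let $\theta'$ be any generic stability condition. By Section \ref{s_flopall}, the expansion of $\Omega_{g,n}$ in the direction $\theta'$ counts curves in $\cM_{\theta',0}(\bv,\bw)$. So it contains only exponents with $\theta'\cdot\beta\ge0$.

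Hence, on the exponents of the product, $\theta'$ is bounded below by its minimum on the zonotope. As this holds for a dense set of directions $\theta'$, the exponents lie in the zonotope. \qed

\subsubsection{Example}\label{s_example}
For $X=T^*\mathbb P^{w-1}$ with $w\ge4$, the Bethe equation is $P(x)=\tq\,P(x+\hbar)$. As $\tq\to1$, exactly one solution escapes, with $x\sim w\hbar/(1-\tq)$. On this branch $\Delta(x)$ grows like $x^{2w-2}$. So $d=w-1=\frac12\dim X$, and $\Omega_{g,n}$ has a pole of order exactly $(2g-2+n)(w-1)$ at $\tq=1$.

\begin{thebibliography}{99}

\bibitem{AO} M.~Aganagic and A.~Okounkov, \emph{Quasimap counts and Bethe eigenfunctions}, arXiv:1704.08746.

\bibitem{BD} T.~M.~Botta and B.~Davison, \emph{Okounkov's conjecture via BPS Lie algebras}, arXiv:2312.14008.

\bibitem{BM} A.~Brini and J.~Ma, \emph{Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.

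\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem{CDG} G.~Cotti, B.~Dubrovin and D.~Guzzetti, \emph{Isomonodromy deformations at an irregular singularity with coalescing eigenvalues}, Duke Math. J. \textbf{168} (2019).

\bibitem{DS} A.~D\"anzer and Y.~Schuler, \emph{Gromov--Witten theory of the local model of the standard flop}, arXiv:2611.01260.

\bibitem{Giv} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. \textbf{1} (2001).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem{IPT} A.~Iribar L\'opez, R.~Pandharipande and H.-H.~Tseng, \emph{Gromov--Witten theory of $\mathsf{Hilb}^n(\C^2)$ and Noether--Lefschetz theory of $\mathcal A_g$}, arXiv:2506.12438.

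\bibitem{Ir} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. \textbf{21} (2017).

\bibitem{Lo} E.~Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem{MG} I.~Mashanova-Golikova, \emph{Hermitian property and the simplicity of spectrum of Bethe subalgebras in Yangians}, Funct. Anal. Appl. \textbf{56} (2022).

\bibitem{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019), arXiv:1211.1287.

\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. \textbf{212} (2018).

\bibitem{NS} N.~Nekrasov and S.~Shatashvili, \emph{Supersymmetric vacua and Bethe ansatz}, Nuclear Phys. B Proc. Suppl. \textbf{192--193} (2009).

\bibitem{Ok} A.~Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

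\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{PT} R.~Pandharipande and H.-H.~Tseng, \emph{Higher genus Gromov--Witten theory of $\mathsf{Hilb}^n(\C^2)$ and CohFTs associated to local curves}, arXiv:1707.01406.

\bibitem{Sa} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem{SV} O.~Schiffmann and E.~Vasserot, \emph{Cohomological Hall algebras of quivers and Yangians}, arXiv:2312.15803.

\bibitem{Sm} A.~Smirnov, \emph{Rationality of capped descendent vertex in K-theory}, arXiv:1612.01048.

\bibitem{Tel} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. \textbf{188} (2012).

\bibitem{TY} H.-H.~Tseng and X.~Yan, \emph{Elliptic Gromov--Witten invariants of instanton moduli}, arXiv:2611.21173.

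\bibitem{Wi} G.~Williamson, \emph{Local Hodge theory of Soergel bimodules}, Acta Math. \textbf{217} (2016).

\end{thebibliography}

\end{document}
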